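\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.15in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}\newcommand{\A}{\mathbb A}\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}\newcommand{\un}{\mathbf 1}
\newcommand{\Hh}{\mathcal H}\newcommand{\Mm}{\mathcal M}\newcommand{\Yy}{\mathcal Y}
\newcommand{\Ll}{\mathcal L}\newcommand{\Bb}{\mathcal B}\newcommand{\Oo}{\mathcal O}
\newcommand{\bb}{\mathfrak b}\newcommand{\pp}{\mathfrak p}
\newcommand{\hG}{\widehat G}\newcommand{\hU}{\widehat U}\newcommand{\hT}{\widehat T}
\newcommand{\LG}{{}^LG}\newcommand{\tT}{\widetilde T}\newcommand{\tL}{\widetilde L}
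\newcommand{\vt}{\vartheta}\newcommand{\bs}{\backslash}
\newcommand{\DK}{\mathrm{DK}}\newcommand{\Dmon}{\mathrm D_{\mathrm{mon}}}
\newcommand{\Dperf}{\mathrm D_{\mathrm{perf}}}\newcommand{\tw}{\mathrm{tw}}
\newcommand{\lc}{\mathrm{l.c.}}\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\SBim}{SBim}\DeclareMathOperator{\Ch}{Ch}

\begin{document}
\title[Twisted $K$-motives and real groups]{Twisted $K$-motives, Real Groups and the Global Soergel Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Koszul duality between universal monodromic sheaves for the real forms of an adjoint group and $K$-motives on the Hecke stack of the Langlands dual group. It covers every real form in an inner class and every monodromy at once, with coefficients in $\Z[\frac12,i]$. For adjoint groups this establishes a corrected form of Eberhardt's global Soergel conjecture. The correction is necessary: homotopy fixed points have to be replaced by a twisted sector of the homotopy orbits.

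The proof rests on a rigidity theorem, which determines certain module categories over $K$-theory Soergel bimodules from data of relative rank one. It needs no Whittaker functional and hence applies to real forms that are not quasi-split.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
\subsection{Motivation}
Let $G\supset B\supset T$ be a simply connected semisimple complex group with a Borel subgroup, a maximal torus and a pinned involution $\theta$, possibly trivial. These data determine an inner class of real forms of the adjoint Langlands dual group $\hG$. We index the forms by their Satake diagrams $I$ and write $\hG_I$ for the groups of real points.

The representations of $\hG_I$ are governed by monodromic sheaves on $\hU\bs\hG/\hG_I$, where $\hU\subset\hG$ is a maximal unipotent subgroup. The monodromy is a point of $T$, the exponential of the infinitesimal character. For a fixed monodromy, Vogan's character duality \cite{V,ABV} compares these sheaves with sheaves on a space of Langlands parameters. Soergel \cite{So} conjectured that the comparison comes from a Koszul duality.

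The space of Langlands parameters jumps when the monodromy moves, and one would like a single statement over all of $T$, see \cite{BN}. For complex groups, the universal Koszul duality of \cite{Ta,E1,EE} is such a statement. It identifies sheaves with arbitrary monodromy with genuinely equivariant $K$-motives. For real groups, Eberhardt \cite{E2} proposed the \emph{global Soergel conjecture}
\begin{equation}\label{eq:conj}
\DK([B\bs G/B]^{h\theta})\simeq \Dmon([\hU\bs\hG/\hU]^{h\widehat\theta}).
\end{equation}

Taken literally, \eqref{eq:conj} fails. Let $G=\mathrm{SL}_2$ and $\theta=1$. The homotopy fixed points on the left are two copies of $\pt/B$, and they contribute two copies of $\Dperf(\Z[t^{\pm1}])$. On the right, the compact form contributes a direct summand $\Dperf(\Z)$. So the problem is to find the right category of $K$-motives and to prove the equivalence for it.

\subsection{Real groups via $K$-motives}
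We use homotopy orbits instead of homotopy fixed points. Let $C_4=\langle\gamma\rangle$ be cyclic of order four and let $\LG=G\rtimes C_4$, where $\gamma$ acts by $\theta$. Let $\gamma$ act on two copies of the flag variety $\Bb$ by $(\bb_1,\bb_2)\mapsto(\theta\bb_2,\theta\bb_1)$. We put
\[\Yy=(\Bb\times\Bb)/\LG=[B\bs G/B]_{hC_4}.\]
A faithful character $\epsilon$ of $C_4$ acts on the reduced $K$-motives on $\Yy$. After inverting $2$, we call the direct summand on which $\epsilon^2=-1$ the category of \emph{twisted $K$-motives}. It is linear over
\[\Lambda=\Z[\tfrac12,\epsilon]/(\epsilon^2+1)=\Z[\tfrac12,i].\]
Let $\DK^\tw(\Yy)_\lc$ be the subcategory generated by the Brauer twists of the constant motives on the strata, see Section~\ref{sec:strata}.

Twisted $K$-theory is concentrated on the fixed points of elements $y\in G\gamma$. The fixed locus of $y$ in $\Bb\times\Bb$ is the variety of Borel subgroups normalized by $y^2$, with its action of the centralizer of $y$. These are the parameter spaces of \cite{ABV,BN}, which explains the choice of $\Yy$.

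\begin{theorem*}[Theorem~\ref{thm:main}]
There is an equivalence
\[\bigoplus_I\Dmon(\hU\bs\hG/\hG_I,\Lambda)\simeq\DK^\tw(\Yy)_\lc\]
of module categories over the Hecke category. Here $I$ runs through all real forms in the inner class.
\end{theorem*}
The equivalence extends to any $\Lambda$-algebra of coefficients, in particular to $\C$ and to algebraically closed fields of any odd characteristic. For the quasi-split form it describes the monodromic category through a convolution algebra in equivariant $G$-theory, see Corollary~\ref{cor:qs}. This is an Archimedean analog of the $K$-motivic Springer theory of \cite{E2}.

\subsection{Rigidity of real Hecke modules}
In Section~\ref{sec:rigidity}, we define \emph{real Hecke modules}. They are module categories over Soergel bimodules, generated by one object $E$ that behaves like a universal principal series.
\begin{theorem*}[Theorem~\ref{thm:rigid}]
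Two real Hecke modules of the same type $I$ are equivalent, provided that one of them is non-split.
\end{theorem*}
Over the fraction field of $\End(E)$, such a module is described by intertwining operators. The integral structure is a gluing along the fixed divisors of the reflections in the relative Weyl group. We show that the square of the gluing datum is determined by an analog of Harish-Chandra's $\mu$-function. Once the square roots are matched, the braid relations match automatically.

In Sections~\ref{sec:mon} and~\ref{sec:K}, we check the axioms on both sides by calculations on projective lines. Section~\ref{sec:main} puts the results together.

\subsection{Relation to earlier work}
Bezrukavnikov--Vilonen \cite{BV} proved Soergel's conjecture for the principal block of a quasi-split group at a regular integral infinitesimal character. Ionov--Yun \cite{IY} developed tilting sheaves for orbits of real groups with unipotent monodromy, and gave another proof for quasi-split adjoint groups. Both proofs use a Soergel functor of Whittaker type, which vanishes if the group is not quasi-split. We know of no earlier result of this kind that lets the monodromy vary.

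Several of our tools are adapted from elsewhere. Reduction to codimension one goes back to \cite{AJS}, and normalizing intertwining operators by $\mu$-functions to \cite{KS}. The bases in Lemma~\ref{lem:basis} are a form of the antispherical light leaves of \cite{LW}. Lemma~\ref{lem:LV} is a $K$-motivic version of the calculations of Lusztig--Vogan \cite{LV}, and its last part imitates Lusztig's use of central characters to prove cleanness.

\subsection{Scope}
We treat adjoint groups $\hG$ only, and we invert $2$. As in universal Koszul duality, there is no grading. The right-hand side of \eqref{eq:conj} involves the fixed groups of Cartan involutions, whereas we work with the real groups themselves. The two descriptions are related by the Matsuki correspondence for sheaves \cite{MUV,IY}, which we neither use nor reprove.

\section{Root data and Soergel bimodules}
This section fixes notation and collects the combinatorics that both sides share.

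\subsection{Twisted involutions}
Let $X=X^*(T)=X_*(\hT)$, let $\Sigma\subset X$ be the root system and $W$ the Weyl group. We identify simple roots with simple reflections. For a set $I$ of simple roots we use the usual notation $\Sigma_I$, $W_I$, $w_I$, $\rho_I$. We write $W^I$ for the minimal representatives of $W/W_I$.

A \emph{twisted involution} is an element $w\in W$ with $\theta(w)=w^{-1}$. It defines an involution $\vt_w=w\theta$ of $X$ and a ring $S_w=\Lambda[X^{\vt_w}]$. A root $\alpha$ is \emph{fixed} or \emph{negated} for $w$ if $\vt_w\alpha=\alpha$ or $\vt_w\alpha=-\alpha$, and \emph{complex} otherwise.

A simple root $\alpha$ with reflection $s$ is an \emph{ascent} if $\vt_w\alpha>0$, and a \emph{descent} otherwise. For an ascent we put $w^+=sw\theta(s)$ if $\alpha$ is complex and $w^+=sw$ if $\alpha$ is fixed. In the complex case $s$ induces an isomorphism $S_w\to S_{w^+}$. A \emph{path} is a sequence of complex ascents $s_1,\dots,s_k$, which we record by the product $u=s_k\cdots s_1$.

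The twisted involutions without complex descents are the elements $w_I$ such that $\theta=-w_I$ on $I$. Such a set $I$ is \emph{admissible} if $\langle2\rho_I,\alpha^\vee\rangle$ is even for every simple root $\alpha=\theta\alpha$ outside $I$.

\begin{lemma}\label{lem:class}
Let $\theta=-w_I$ on $I$ and put $\vt=w_I\theta$. There is a class $\lambda_I\in X^{-\vt}/(1-\vt)X$ with $\langle\lambda_I,\alpha^\vee\rangle$ odd for all $\alpha\in I$ if and only if $I$ is admissible. In this case the class is unique.
\end{lemma}
\begin{proof}
The fundamental weights outside $I$ span a permutation module $X_0$ for $\vt$, and $\vt=-1$ on $X/X_0$. So $H^1(\vt,X)$ injects into $H^1(\vt,X/X_0)=(\Z/2)^I$. Let $\nu$ be the sum of the fundamental weights in $I$. The element $(1,\dots,1)$ is in the image if and only if $\nu+\vt\nu=2\nu-2\rho_I$ lies in $(1+\theta)X_0$. This is admissibility.
\end{proof}

\subsection{Satake diagrams}\label{sec:satake}
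We recall the following facts from \cite{Ar,BT}, see also \cite[Section 2]{Ko}. The admissible sets are the Satake diagrams of the real forms $\hG_I$ in the inner class, that is, they index $H^1(\R,\hG)$. Fix an admissible $I$. Then $\vt=w_I\theta$ is complex conjugation on the cocharacters of a maximally split torus of $\hG_I$. No difference $\alpha^\vee-\vt\alpha^\vee$ is a coroot.

The relative Weyl group is
\[N=\{x\in W\mid\theta(x)=x,\ xI=I\},\]
and the centralizer of $\vt$ in $W$ is $W_I\rtimes N$. The Coxeter generators of $N$ are the elements $n=w_{I_n}w_I$, where $I_n$ is the union of $I$ and one further $\theta$-orbit of simple roots. Lengths add in $N$ if and only if they add in $W$. The group $N$ acts simply transitively on the chambers of $X^\vt_\R$.

This has a consequence that we will need. If a $\theta$-fixed $x\in W$ maps an admissible set $I'$ to $I$, then $I'=I$. Indeed, after composing with an element of $N$, the element $x$ maps a dominant weight with stabilizer $W_{I'}$ to a dominant weight with stabilizer $W_I$.

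The sums of fundamental weights over the $\theta$-orbits outside $I$ form a basis of $X^\vt$. So a simple coroot from $I_n\setminus I$ restricts to a \emph{surjection} $a_n^\vee\colon X^\vt\to\Z$. We have $n\lambda=\lambda-\langle\lambda,a_n^\vee\rangle a_n$, where the elements $a_n\in X^\vt$ are linearly independent.

\begin{lemma}\label{lem:factor}
For each generator $n$ there are paths $u_1,u_2$ from $w_I$ to a common twisted involution $w$ such that $n=u_2^{-1}cu_1$, with lengths adding. Here $c=1$, or $c=s_\alpha$ for a simple root $\alpha$ that is fixed for $w$.
\end{lemma}
\begin{proof}
The fixed space of $\vt$ in $\R\Sigma_{I_n}$ is $\R a_n$. Choose a generic $v$ in the $(-1)$-eigenspace that is positive on the coroots of $I$. As $r$ decreases from $\infty$ to $-\infty$, the point $v+ra_n$ moves from the dominant chamber of $\Sigma_{I_n}$ to its image under $n$. It crosses the walls of the roots outside $\Sigma_I$ one at a time.

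The walls of complex roots $\beta$ and $\vt\beta$ are crossed at opposite nonzero values of $r$. There is at most one positive fixed root, and its wall is crossed at $r=0$. Hence the crossings with $r>0$ form a path $u_1$, and those with $r<0$, read backwards, form a path $u_2$. They have the same end because $n$ commutes with $\vt$.
\end{proof}

\begin{lemma}\label{lem:frame}
For each generator $n$ there is a sequence of complex ascents and descents in $I_n$, with product $u$, leading from $w_I$ to a twisted involution $w$ with the following property. There is a $\vt_w$-orbit $J\subset I_n$ of simple roots whose coroots restrict to $\pm u(a_n^\vee)$ on $X^{\vt_w}$.
\end{lemma}
\begin{proof}
Let $b$ be the coroot of an element of $I_n\setminus I$. If $\vt b=b$, put $J_0=\{b\}$. Otherwise $b$ and $\vt b$ form an angle $\pi/2$ or $2\pi/3$, since their difference is not a coroot. The coroots in their span form a system of type $A_1\times A_1$, $A_2$ or $B_2$. Type $G_2$ is excluded because its real forms are split or compact. In the first two cases put $J_0=\{b,\vt b\}$. In the third case $b$ is long, and we put $J_0=\{(b+\vt b)/2\}$.

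In each case $J_0$ restricts to $a_n^\vee$ and is a base of the coroots in its span. So $J_0$ is simple for some chamber of $\Sigma_{I_n}$. Reflections in fixed and negated roots commute with $\vt$. Applying them to $J_0$ and the chamber, we may assume that the positive fixed and negated roots are positive on the chamber. A minimal gallery from the dominant chamber then crosses only complex walls.
\end{proof}

\subsection{The Hecke category}\label{sec:hecke}
Let $R=\Lambda[X]$ and let $\SBim$ be the category of $K$-theory Soergel bimodules. It consists of the summands of sums of \emph{Bott--Samelson bimodules}, the products of the $B_s=R\otimes_{R^s}R$. Put $\Hh=\Ch^b(\SBim)$. Throughout, categories of complexes, sheaves and motives are stable $\infty$-categories, and generation includes passing to summands.

By \cite{EE}, see also \cite{Ta,E1}, the monoidal category $\Hh$ is equivalent to locally constant reduced $K$-motives on $B\bs G/B$ and to universal monodromic sheaves on $\hU\bs\hG/\hU$. Soergel bimodules correspond to pure and to tilting objects, respectively. We use the following standard properties of the standard and costandard objects $\Delta_x$ and $\nabla_x$.
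\begin{enumerate}
\item $\Delta_s$ is the fiber of $B_s\to\un$. We have $\Delta_x\Delta_y\cong\Delta_{xy}$ if lengths add, and $\nabla_x\cong\Delta_{x^{-1}}^{-1}$.
\item $B_s$ is self-dual, $B_s\Delta_s\cong B_s$, and $B_s\Delta_x\cong\Delta_xB_{s'}$ if $sx=xs'$.
\item $\Hom^*(\Delta_x,\nabla_y)$ is $R$ for $x=y$ and zero otherwise. Also $\Hom^*(\Delta_x,\Delta_y)=0$ unless $x\le y$. Bott--Samelson bimodules have a standard and a costandard filtration.
\item $\End^*(\Delta_x)=R$, and the left and right actions of $R$ differ by $x$.
\item Let $k_x\colon\Delta_{x^{-1}}\Delta_x\to\un$ be adjoint to a generator of $\Hom(\Delta_x,\nabla_x)$. Up to a unit, it is the composite of the $k_s$ along a reduced word. The cone of $k_{s_\alpha}$ is the cone of $1-e^\alpha$ on $\Delta_{s_\alpha}$.
\end{enumerate}
We write $\Hh_J\subset\Hh$ for the monoidal stable subcategory generated by the $B_s$ with $s\in J$.

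\section{Rigidity of real Hecke modules}\label{sec:rigidity}
We isolate the properties shared by the two sides of the duality and show that they determine a module category.

\subsection{Real Hecke modules}
Fix an admissible $I$. Put $S=S_{w_I}$ and let $Q$ be its fraction field. Let $\mathcal C$ be the set of twisted involutions reached from $w_I$ by complex ascents and descents.

For an object $E$ of an $\Hh$-module and $C\in\Hh$ we put
\[h(C)=\Hom^*(CE,E).\]
There is an associative product $h(C)\times h(C')\to h(CC')$, given by $ff'=f\circ Cf'$. So $h(C)$ is a bimodule over $h(\un)$. For $b\colon C'\to C$ and $f\in h(C)$ we write $f\circ b\in h(C')$.

\begin{definition}\label{def:real}
A \emph{real Hecke module of type $I$} is an idempotent complete $\Hh$-module $\Mm$, generated by an object $E$, with the following properties.
\begin{enumerate}
\item[(H1)] $h(\un)=S$, the ring $R$ acts on $E$ by $e^\lambda\mapsto e^{\lambda+\vt\lambda}$, and $B_sE=0$ for $s\in I$.
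\item[(H2)] Let $x$ be minimal in $W_IxW_I$. If $x\notin N$, then $h(\Delta_x)=0$. If $x\in N$, then $h(\Delta_x)=S\tau_x$ is free of rank one in degree zero. If lengths add, $\tau_x\tau_{x'}$ generates $h(\Delta_{xx'})$.
\item[(H3)] For $w\in\mathcal C$ there are objects $E_w$ and exact functors $F_w\colon\Mm\to\Dperf(S_w)$. They satisfy $F_wE_w=S_w=\End(E_w)$ and $F_wE_{w'}=0$ for $w'\ne w$. We have $E_{w_I}=E$, and $F_{w_I}$ induces $\Hom^*(-,E)=\Hom^*(F_{w_I}-,S)$. For a complex ascent $s$ there are isomorphisms
\[\Delta_sE_w\cong E_{w^+},\qquad F_w\Delta_s\cong F_{w^+},\]
compatible with $s\colon S_w\to S_{w^+}$.
\item[(H4)] Let the simple root $\alpha$, with reflection $s$, be fixed for $w\in\mathcal C$. There is a map $\psi\colon\Delta_sE_w\to E_w$ such that $F_w\psi$ is an isomorphism and
\[\psi\circ\Delta_s(e^\lambda)=(-1)^{\langle\lambda,\alpha^\vee\rangle}e^{s\lambda}\circ\psi.\]
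The cone of $F_w(\Delta_s\psi)$ lies in degree zero. As a module over $\End(E_w)$, it is an extension of two copies of $S_w/(1-e^\alpha)$.
\end{enumerate}
\end{definition}

Call $r\in R$ \emph{generic} if its image in $S$ is nonzero. For instance, $1-e^\beta$ is generic for $\beta\notin\Sigma_I$. So for $x\in N$ the cone of $k_x$ is annihilated by a generic element.

\begin{lemma}\label{lem:mu}
Let $n$ be a generator of $N$.
\begin{enumerate}
\item We have $\tau_nf=n(f)\tau_n$ for $f\in S$, where $n(e^\lambda)=e^\lambda\tilde a_n^{-\langle\lambda,a_n^\vee\rangle}$ and $\tilde a_n=\pm e^{a_n}$. The sign does not depend on $\Mm$.
\item In $Q\otimes_Sh(\Delta_n^2)$ we have $\tau_n^2=\mu_nk_n$. Up to a unit of $S$, the element $\mu_n\in Q^\times$ does not depend on $\Mm$. Moreover, $n(\mu_n)/\mu_n$ does not depend on $\Mm$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $n=u_2^{-1}cu_1$ as in Lemma~\ref{lem:factor} and identify $\Delta_{u_1}E\cong E_w\cong\Delta_{u_2}E$. Put $\psi=\mathrm{id}$ if $c=1$.

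If $s$ is a complex ascent for $v\in\mathcal C$, then the cone of $k_s\colon\Delta_s^2E_v\to E_v$ is built from $E_{v^+}$. So $F_v(k_s)$ is an isomorphism. By (H3) and (H4), the functor $F_{w_I}$ therefore sends $k_{u_2}\circ\Delta_{u_2^{-1}}\psi$ to an isomorphism. Hence this morphism is $\tau_n$ up to a unit. This proves (1), since for $c=s_\alpha$ the coroot $u_1^{-1}\alpha^\vee$ restricts to a multiple of $a_n^\vee$.

Exchanging $u_1$ and $u_2$ gives a second expression for $\tau_n$. We use one expression for each factor of $\tau_n^2$. The morphisms $\Delta_uk_u$ and $k_{u^{-1}}\Delta_u$ generate the same free $R$-module. So, up to units,
\[\tau_n^2=k_{u_1}\circ\Delta_{u_1^{-1}}(\psi\circ\Delta_c\psi)\circ k_{u_2^{-1}},\qquad
k_n=k_{u_1}\circ\Delta_{u_1^{-1}}(k_c)\circ k_{u_2^{-1}},\]
where $k_{u_2^{-1}}$ cancels the middle factor $\Delta_{u_2}\Delta_{u_2^{-1}}$. If $c=1$, then $\mu_n$ is a unit.

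If $c=s_\alpha$, then $\mu_n$ is the ratio of the two maps $F_w(\Delta_c^2E_w)\to S_w$ induced by $\psi\circ\Delta_c\psi$ and $k_c$. Their cones are torsion modules in degree zero. Their divisors are those of $(1-e^\alpha)^2$ and $1-e^{2\alpha}$, by (H4) and Section~\ref{sec:hecke}(5). So $\mu_n=(1-e^\alpha)/(1+e^\alpha)$ up to a unit.

The last claim follows from $\tau_n\cdot\tau_n^2=\tau_n^2\cdot\tau_n$.
\end{proof}

By (H2), the automorphisms in (1) define a faithful action of $N$ on $S$. An element $m$ of an $S$-bimodule has \emph{type} $x\in N$ if $mf=x(f)m$ for all $f\in S$. Let $h_1(C)\subset h(C)$ be the elements of type $1$.

Put $t_n=1-\tilde a_n$. Since $a_n^\vee$ is surjective, $t_n$ generates the ideal spanned by all $f-n(f)$. As $\langle a_n,a_n^\vee\rangle=2$, the weight $a_n$ is primitive or twice a primitive weight. So $S/t_n$ is a product of one or two Laurent polynomial rings over $\Lambda$.

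\subsection{Bases}
For each generator $n$ fix a reduced word in $W$, with Bott--Samelson bimodule $B_n$. For each $x\in N$ fix a reduced word in $N$. Let $B_x$ and $\tau_x$ be the products of the $B_n$ and $\tau_n$ along this word.

\begin{lemma}\label{lem:basis}
Let $A$ and $A'$ be Bott--Samelson bimodules.
\begin{enumerate}
\item In $\Hh$, the object $A$ has a filtration with subquotients $\Delta_xC_x$ for $x\in W^I$, in which larger $x$ occur as subobjects. Each $C_x$ is a direct sum of Bott--Samelson bimodules for $W_I$.
\item $h(A)$ is a free $S$-module in degree zero. There are $g_n\in h(B_n)$ that restrict to $\tau_n$ on $\Delta_n$. For any such choice, let $g_x\in h(B_x)$ be their products. Then $h(A)$ has a basis of elements $g_x\circ\ell$, where the morphisms $\ell\colon A\to B_x$ depend only on $A$ and $I$. The basis elements with $x=1$ span $h_1(A)$.
\item The product $h_1(A)\otimes_Sh_1(A')\to h_1(AA')$ is split injective.
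\end{enumerate}
\end{lemma}
\begin{proof}
(1) Let $x\in W^I$. If $sx\in W^I$, then $B_s\Delta_x$ is an extension of $\Delta_x$ and $\Delta_{sx}$. Otherwise $sx=xs'$ with $s'\in I$, and $B_s\Delta_x\cong\Delta_xB_{s'}$. So left multiplication by $B_s$ preserves the class of iterated extensions of objects $\Delta_xC$ of the stated form. We can order and collect the pieces, because $\Hom^*(\Delta_xC,\Delta_{x'}C')=0$ unless $x\le x'$, and $\Hom^1(\Delta_xC,\Delta_xC')=0$.

(2) By (H1) we have $\Delta_sE\cong E[-1]$ for $s\in I$. Write $x\in W^I$ as $ux_0$ with $u\in W_I$ and $x_0$ minimal in its double coset. Then $h(\Delta_x)$ is a shift of $h(\Delta_{x_0})$, and $x_0\in N$ forces $u=1$. So $h(\Delta_x)=0$ for $x\in W^I\setminus N$. Moreover, $C_xE$ is a sum of copies of $E$, one for each summand $\un$ of $C_x$. Hence $h(A)$ is filtered by copies of the $S\tau_x$. The same holds for the quotient of $B_n$ by $\Delta_n$, so $g_n$ exists.

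For each summand $\un$ of $C_x$ consider the composite $\Delta_xC_x\to\Delta_x\to B_x$. It extends to the quotient of $A$ in which $\Delta_xC_x$ is the first subobject. Indeed, the remaining pieces have standard filtrations and $B_x$ has a costandard filtration. This defines $\ell$, and the elements $g_x\circ\ell$ lift a basis of the associated graded module. The last claim holds because $N$ acts faithfully on $S$.

(3) The basis of $h_1(A')$ defines a map $A'\to\un^{\oplus m}$. Its fiber $D$ is an iterated extension of objects $\Delta_xC$, and hence so is $AD$. So $h(AD)$ is free in degree zero, and $h(A)^{\oplus m}\to h(AA')$ is split injective. Finally, $h_1(A)$ is a summand of $h(A)$.
\end{proof}

Let $\mathcal P\subset\Mm$ be the additive idempotent complete subcategory generated by the objects $AE$. By duality,
\begin{equation}\label{eq:dual}
\Hom^*(AE,A'E)=h(A'^\vee A),
\end{equation}
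which lies in degree zero. Hence $\Mm\simeq\Ch^b(\mathcal P)$ as $\Hh$-modules. Under \eqref{eq:dual}, composition and the action of $\SBim$ are expressed through the product on $h$ and the duality morphisms. So $\Mm$ is determined by the functor $h$ on Bott--Samelson bimodules together with its product.

\subsection{Generic comparison}
Put $h_Q(C)=Q\otimes_Sh(C)$. Nonzero elements of $S$ also act invertibly on the right, so the product extends to $h_Q$. Let $\Mm'$ be a second real Hecke module of type $I$. We mark its data with a prime.

\begin{lemma}\label{lem:generic}
The space $h_Q(A)$ is spanned by the elements $\tau_x\circ b$ with $x\in N$ and $b\colon A\to\Delta_x$. There is a natural isomorphism of bimodules
\[\phi\colon h_Q(A)\to h'_Q(A),\qquad\tau_x\circ b\mapsto\tau'_x\circ b.\]
It is multiplicative if $\mu_n=\mu_n'$ for all $n$ and the $\tau_n$ satisfy the same braid relations as the $\tau'_n$.
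\end{lemma}
\begin{proof}
The module $\Hom^*(\Delta_x,\Delta_y)$ is annihilated by all elements $x^{-1}r-y^{-1}r$. The pointwise stabilizer in $W$ of the subtorus $(T^\vt)^\circ$ is $W_I$. So one of these elements is generic unless $xW_I=yW_I$. Hence the filtration in Lemma~\ref{lem:basis}(1) splits after inverting the generic elements.

The projections of this splitting give a basis of $h_Q(A)$ of the form $\tau_x\circ b$. The inclusions show that an element of $h_Q(A)$ vanishes if it vanishes along all $\iota\colon\Delta_y\to A$ with $y\in N$. So a sum $\sum_jf_j\tau_{x_j}\circ b_j$ is zero if and only if
\[\sum_{x_j=y}f_j\cdot(b_j\iota)=0\quad\text{for all $y$ and $\iota$},\]
where $b_j\iota\in\End(\Delta_y)=R$ is mapped to $S$. This condition does not involve $\Mm$, so $\phi$ is well defined and bijective.

We have $(\tau_x\circ b)(\tau_{x'}\circ b')=(\tau_x\tau_{x'})\circ(b\otimes b')$. Any word in the generators of $N$ reaches the chosen reduced word by braid moves and by deleting squares. Under the hypothesis, these steps express $\tau_x\tau_{x'}$ and $\tau'_x\tau'_{x'}$ through $\tau_{xx'}$ and $\tau'_{xx'}$ by the same formula.
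\end{proof}

In particular, $h_Q(A)$ is the direct sum of its components of the various types. The map $\phi$ identifies $h_1(A)$ with $h_1'(A)$. For $A\in\Hh_{I_n}$ only the types $1$ and $n$ occur.

\subsection{The rigidity theorem}
\begin{definition}
A real Hecke module is \emph{non-split} if the following holds for every generator $n$ and every prime factor $t$ of $t_n$. For some $C\in\Hh_{I_n}$, the localization $h(C)_{(t)}$ is not the direct sum of a bimodule of type $1$ and a bimodule of type $n$.
\end{definition}

\begin{theorem}\label{thm:rigid}
Let $\Mm$ and $\Mm'$ be real Hecke modules of type $I$, and assume that $\Mm$ is non-split. Then there is an equivalence of $\Hh$-modules $\Mm\simeq\Mm'$ that sends $E$ to $E'$.
\end{theorem}
\begin{proof}
We rescale the $\tau'_n$ by units so that $\phi$ becomes multiplicative and maps $h$ onto $h'$.

\emph{Step 1: the gluing datum.} Fix a generator $n$. Write $g_n=p+q$ in $h_Q(B_n)$, with $p$ of type $1$ and $q$ of type $n$. For $f\in S$, the element $fg_n-g_nn(f)=(f-n(f))p$ lies in $h_1(B_n)$. So $t_np\in h_1(B_n)$. Let
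\[\xi_n\in h_1(B_n)/t_nh_1(B_n)\]
be the class of $t_np$. It depends only on $\tau_n$.

We claim that $\xi_n$ is nonzero modulo each prime factor $t$ of $t_n$. Otherwise $p\in h(B_n)_{(t)}$. By Lemma~\ref{lem:basis}(2), the module $h(A)_{(t)}$ would then split by types for every Bott--Samelson bimodule $A\in\Hh_{I_n}$. The same would follow for complexes, contrary to the assumption.

\emph{Step 2: matching in rank one.} The component of type $n$ in $h_Q(B_n)$ is one-dimensional, and $q$ restricts to $\tau_n$ on $\Delta_n$. So $\phi(q)=q'$. Moreover, $q^2=\mu_n\eta$ and $q'^2=\mu'_n\eta$ for one and the same $\eta\in Q\otimes h_1(B_n^2)$.

The component of type $1$ of $g_n^2$ is $p^2+q^2$. By Lemma~\ref{lem:basis}(2) and Step 1, it lies in $t_n^{-1}h_1(B_n^2)$. Hence
\[\xi_n^2\equiv-t_n^2\mu_n\eta\quad\text{and}\quad\xi_n'^2\equiv-t_n^2\mu'_n\eta\pmod{t_n}.\]
By Lemma~\ref{lem:mu}, $e=\mu_n/\mu_n'$ is an $n$-invariant unit of $S$. Lemma~\ref{lem:basis}(3) gives
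\[\xi_n\otimes\xi_n=e\,\xi'_n\otimes\xi'_n.\]
So on each factor of $S/t_n$ we have $\xi_n=v_0\xi_n'$ for a rational function $v_0$ with $v_0^2=e$. The factor is normal, so $v_0$ is a unit.

Lift $v_0$ from one factor to a unit $v\in S$. Then $v\,n(v)$ and $e$ are $n$-invariant units that agree on this factor. Their ratio is a scalar times $e^\lambda$, with $n\lambda=\lambda$ and $\lambda\in\Q a_n$. So $v\,n(v)=e$. If there is a second factor, it follows that $v=\pm v_0$ there. We correct this sign, if necessary, by multiplying $v$ with the square root of $\tilde a_n$ that is $1$ on the first factor. This does not change $v\,n(v)$.

Now replace $\tau_n'$ by $v\tau_n'$. Then $\mu'_n=\mu_n$ and $\xi'_n=\xi_n$. The second equality says that $\phi(g_n)\in h'(B_n)$, so we may take $g'_n=\phi(g_n)$. By Lemma~\ref{lem:basis}(2), $\phi$ identifies $h(A)$ with $h'(A)$ for all $A\in\Hh_{I_n}$.

\emph{Step 3: the braid relations.} Let $n_1\ne n_2$ be generators. Write the longest element of $\langle n_1,n_2\rangle$ as $xn=\bar nx$, with $n,\bar n\in\{n_1,n_2\}$ and lengths adding. Fix an isomorphism $\Delta_x\Delta_n\cong\Delta_{\bar n}\Delta_x$. By (H2), the braid relation reads
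\[\tau_x\tau_n=d\,\tau_{\bar n}\tau_x\]
for a unit $d\in S$. We must show that $d=d'$.

The element $x$ maps $I_n$ to $I_{\bar n}$. So conjugation $A\mapsto\bar A=\Delta_xA\Delta_x^{-1}$ matches the Bott--Samelson bimodules of $\Hh_{I_n}$ and $\Hh_{I_{\bar n}}$. Multiplication by $\tau_x$ gives bijections
\[h(A)\to h(\Delta_xA)=h(\bar A\Delta_x)\leftarrow h(\bar A),\]
as one sees from (H2) on the subquotients in Lemma~\ref{lem:basis}(1). Let $\kappa\colon h(A)\to h(\bar A)$ be the composite. It is natural and $x$-semilinear, and it sends $1$ to $1$ and $\tau_n$ to $d\tau_{\bar n}$.

By Step 2, $\phi^{-1}\kappa'\phi\kappa^{-1}$ preserves the lattice $h(B_{\bar n})$. It is the identity in type $1$ and multiplication by $d'/d$ in type $\bar n$. Applying it to $g_{\bar n}$ shows that $(1-d'/d)\xi_{\bar n}=0$. By Step 1, $d'/d\equiv1$ modulo $t_{\bar n}$.

We can choose $\bar n$ to be either $n_1$ or $n_2$, and this only inverts $d'/d$. So $d'/d$ is a unit that is congruent to $1$ modulo both $t_{n_1}$ and $t_{n_2}$. Since $a_{n_1}$ and $a_{n_2}$ are linearly independent, $d'/d=1$.

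\emph{Step 4: conclusion.} By Lemma~\ref{lem:generic}, $\phi$ is multiplicative. So it sends $g_x\circ\ell$ to $g'_x\circ\ell$ and restricts to an isomorphism $h\to h'$. By \eqref{eq:dual}, this gives an equivalence $\mathcal P\simeq\mathcal P'$ of $\SBim$-modules. Now pass to bounded complexes.
\end{proof}

\section{Monodromic sheaves for real groups}\label{sec:mon}
We show that each real form gives a real Hecke module.

\subsection{Strata}
Fix an admissible $I$. The group $\hG_I$ has finitely many orbits $\Oo$ on the flag variety of $\hG$, and they stratify $\hU\bs\hG/\hG_I$. The relative position of $\bb\in\Oo$ and its complex conjugate is a twisted involution $w$.

Up to homotopy, the stratum of $\Oo$ is $\hT/\hT(\R)$, where conjugation acts on $X$ by $\vt_w$. The map $t\mapsto t/\bar t$ shows that this space is aspherical with fundamental group $X^{\vt_w}$. It also shows that $\pi_1(\hT)=X$ maps to this group by $1+\vt_w$. A loop $\lambda\in X^{\vt_w}$ lifts to a path in $\hT$ from $1$ to $\lambda(-1)$.

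Let $\Ll_\Oo$ be the free local system, with stalk and endomorphism ring $S_w$. We define $\Dmon(\hU\bs\hG/\hG_I,\Lambda)$ as the category generated by the extensions by zero $j_!\Ll_\Oo$. Equivalently, its objects are the bounded complexes that are locally constant on the strata and have finitely generated stalks over $R$.

The monodromic realization of $\Hh$ acts by convolution. The object $\Delta_x$ acts by $p_!q^*[\ell(x)]$, where $p$ and $q$ are the projections from the correspondence defined by $\hU\dot x\hU$.

We recall how a line of simple type $\alpha$ through a point of $\Oo$ meets the orbits, see \cite{Wo,IY}.
\begin{enumerate}
\item If $\alpha$ is a complex ascent, it meets $\Oo$ in one point. The rest lies in one orbit over $w^+$.
\item If $\alpha$ is fixed, it meets $\Oo$ in a circle $\R\PP^1$. The two complementary discs lie over $w^+$.
\item If $\alpha$ is negated, then either we are in a disc as in (2), or $\alpha$ is \emph{compact}. In the latter case the line is an orbit of a subgroup of $\hG_I$ isogenous to $\mathrm{SU}(2)$.
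\end{enumerate}
The closed orbit $\Oo_c$ consists of the Borel subgroups that lie in a minimal real parabolic subgroup. It lies over $w_I$, and it is the only orbit all of whose descents are compact.

\subsection{Verification of the axioms}
\begin{proposition}\label{prop:mon}
The category $\Dmon(\hU\bs\hG/\hG_I,\Lambda)$ is a real Hecke module of type $I$, with $E=j_!\Ll_{\Oo_c}$.
\end{proposition}
\begin{proof}
We begin with three calculations for an arbitrary orbit $\Oo$.

In case (1), base change gives $\Delta_sj_!\Ll_\Oo\cong j_!\Ll_{\Oo^+}[1]$. It also shows that the restriction of $\Delta_sC$ to $\Oo$ is the restriction of $C[-1]$ to $\Oo^+$. The fundamental groups are identified by $s$.

In case (2), the stalk of $\Delta_sj_!\Ll_\Oo$ at a point of $\Oo$ is the compactly supported cohomology of a real line, shifted into degree zero. The group $\hT(\R)$ acts on this line by the root $\alpha^\vee$ of $\hG$. So the restriction to $\Oo$ is $\Ll_\Oo$, transported by $s$ and twisted by the orientation character $\lambda\mapsto(-1)^{\langle\lambda,\alpha^\vee\rangle}$. This gives a triangle
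\begin{equation}\label{eq:realtri}
\mathcal T\to\Delta_sj_!\Ll_\Oo\xrightarrow{\psi}j_!\Ll_\Oo,
\end{equation}
where $\mathcal T$ is extended by zero from the discs.

The stalk of $\mathcal T$ at a point of a disc is the cohomology of the circle, shifted by one. To find the monodromy we work in $\mathrm{SL}_2$, where the correspondence is $\det(v,v')=1$. For $v=(1,i)$ the circle lifts to $v'=ie^{-i\varphi}(\cos\varphi,\sin\varphi)$ with $0\le\varphi\le\pi$. This loop has class $\pm\alpha$. So the stalk is $S_w/(1-e^\alpha)$, in degree zero.

\emph{Generation.} In case (2), let $\Oo^+$ be an orbit that meets the discs. The part of the correspondence that joins $\Oo$ to $\Oo^+$ is a circle bundle over the stratum of $\Oo^+$. Over the stratum of $\Oo$, its fibers are one or two discs. So $\Ll_\Oo$ pulls back to a finite sum of free local systems, and $\mathcal T$ restricts to a nonzero finite sum of copies of $\Ll_{\Oo^+}$. Every orbit other than $\Oo_c$ is of the form $\Oo^+$ as in (1) or (2). By induction on $\ell(w)$, the object $E$ generates.

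\emph{(H1).} Only $B_sE=0$ needs proof. For $s\in I$, the sheaf $E$ is constant on the simply connected fibers $\C^2\setminus0$ over the lines of type $s$. So $\Delta_sE\cong E[-1]$. Then $B_sE\cong B_s\Delta_sE\cong B_sE[-1]$, and a bounded complex with this property is zero.

\emph{(H2).} Since $\Oo_c$ is closed, $h(\Delta_x)$ is dual to the restriction of $\Delta_xE$ to $\Oo_c$. This restriction is computed on the set $Z_x$ of pairs $\bb,\bb'\in\Oo_c$ in position $x$. Let $x$ be minimal in its double coset. By the real Bruhat decomposition, $Z_x$ is empty unless $x\in N$.

For $x\in N$, the Borel subgroup $\bb'$ is determined by $\bb$ and its own minimal real parabolic subgroup. The latter runs through a real Bruhat cell $\R^{\ell(x)}$. So the restriction is a free local system of rank one in degree zero, and $\tau_x$ is an isomorphism on $\Oo_c$. If lengths add, the intermediate Borel subgroup of any pair in $Z_{xx'}$ lies in $\Oo_c$. Hence $\tau_x\tau_{x'}$ is an isomorphism on $\Oo_c$ as well.

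\emph{(H3).} Two sequences of complex reflections from $w_I$ to $w\in\mathcal C$ differ by an element of $N$, which is realized in $\hG_I$. So they lead to the same orbit $\Oo_w$. Put $d=(\ell(w)-\ell(w_I))/2$ and $E_w=j_!\Ll_{\Oo_w}[d]$. Let $F_w$ be the stalk at $\Oo_w$, shifted by $-d$. The axiom is the calculation in case (1).

\emph{(H4).} We use $\psi$ from \eqref{eq:realtri}. The cone of $F_w(\Delta_s\psi)$ is the stalk of $\Delta_s\mathcal T[1]$. It is the compactly supported cohomology of two discs with coefficients in $S_w/(1-e^\alpha)$, shifted by two. This is $(S_w/(1-e^\alpha))^{\oplus2}$ in degree zero.
\end{proof}

\section{Twisted $K$-motives}\label{sec:K}
We decompose the category of twisted $K$-motives on $\Yy$ into non-split real Hecke modules.

\subsection{Strata and Brauer classes}\label{sec:strata}
We write $\DK$ for reduced $K$-motives over $\C$ and use the following results from \cite{E2}. There is a six functor formalism on quotients of quasi-projective varieties by reductive groups, and $f^!\cong f^*$ for $f$ smooth. Morphisms between proper pushforwards of constant motives from smooth stacks are computed by the reduced $G$-theory of the fiber product. Composition is convolution. The reduced $K$-theory of $\pt/\Gamma$ is the representation ring, in degree zero.

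For a stack $\mathcal X$ over $\pt/C_4$, let $\DK^\tw(\mathcal X)$ be the summand of $\DK(\mathcal X)[\frac12]$ on which $\epsilon^2=-1$. It is zero if the structure map factors through $\pt/\langle\gamma^2\rangle$, since $\epsilon^2$ is trivial there. So we may discard any pair of strata that are exchanged by $\gamma$.

The $G$-orbit $O_w\subset\Bb\times\Bb$ is stable under $\gamma$ exactly if $w$ is a twisted involution. Its base point then has stabilizer $\tT_w$ times a unipotent group, where
\[\tT_w=\langle T,y_w\rangle,\qquad y_w=(2\rho^\vee)(i)\,\dot w\gamma\]
and $\dot w$ is the Tits lift. The standard identities for Tits lifts \cite[Section 9.3]{Sp} give the following, for $\alpha$ simple with reflection $s$.
\begin{enumerate}
\item $y_w^2=z\gamma^2$ with $z=(2\rho^\vee)(-1)$ central. This uses $\dot w\theta(\dot w)=(\rho^\vee-w\rho^\vee)(-1)$.
\item If $\alpha$ is a complex ascent, then $\dot sy_w\dot s^{-1}=\alpha^\vee(-1)\,y_{w^+}\,\alpha^\vee(-1)$.
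\item If $\alpha$ is fixed, then $y_w$ acts by $-1$ on the root space of $\alpha$, and $\dot sy_w\dot s^{-1}=\alpha^\vee(-1)y_w$.
\end{enumerate}
By (1), $\tT_w=T\rtimes C_4$. So the Brauer group of $\pt/\tT_w$ is
\[H^1(C_4,X)=X^{-\vt_w}/(1-\vt_w)X.\]
The class of $\lambda\in X^{-\vt_w}$ is that of the line $\PP^1_\lambda$ on which $T$ acts through $\lambda$ and $y_w$ acts by inversion.

Each Brauer class defines an invertible $K$-motive, and sums of classes correspond to tensor products, see \cite{Pa}. We write $\Ll_\lambda$ for the motive attached to $\lambda$, and also for its pullback to the stratum. The motive of $\PP^1_\lambda$ is $\un\oplus\Ll_\lambda$.

The group $\Hom^*(\Ll_\lambda,\Ll_{\lambda'})$ is the Grothendieck group of projective representations of class $\lambda'-\lambda$, in degree zero. An irreducible representation that is induced from $T\times\langle\gamma^2\rangle$ is invariant under $\epsilon^2$. So it vanishes in the twisted part. The other irreducible representations are one-dimensional and exist only for the trivial class. Hence, in $\DK^\tw$,
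\begin{equation}\label{eq:homL}
\Hom^*(\Ll_\lambda,\Ll_{\lambda'})=
\begin{cases}S_w&\text{if $\lambda$ and $\lambda'$ have the same class,}\\0&\text{otherwise.}\end{cases}
\end{equation}
Here $e^\nu\in S_w$ is the character of $\tT_w$ that extends $\nu$ and is trivial on $y_w$.

\begin{definition}
Let $j_w\colon O_w/\LG\to\Yy$ be the inclusion and put $M_{w,\lambda}=j_{w!}\Ll_\lambda$. We let $\DK^\tw(\Yy)_\lc$ be the subcategory generated by all $M_{w,\lambda}$.
\end{definition}

\subsection{The norm}\label{sec:norm}
Let $Z$ and $Z'$ be Bott--Samelson varieties over $\Bb\times\Bb$. Morphisms between the corresponding bimodules are given by $G_0^G(Z\times_{\Bb\times\Bb}Z')$, see \cite{E1,EE}. The product $Z\times\theta(Z)$ is an $\LG$-equivariant correspondence on $\Bb\times\Bb$, where $\gamma$ exchanges the factors.

An equivariant coherent complex $\mathcal F$ on $Z\times_{\Bb\times\Bb}Z'$ gives an $\LG$-equivariant complex $\mathcal F\boxtimes\theta\mathcal F$, as in Atiyah's power operations \cite{At}. For a triangle, the cross terms are induced from $G\times\langle\gamma^2\rangle$. So the class of $\mathcal F\boxtimes\theta\mathcal F$ in twisted $G$-theory is additive in $\mathcal F$. External squares commute with proper pushforward, Gysin pullback and external products. We obtain a monoidal $\Lambda$-linear functor, the \emph{norm}, from $\SBim$ to the homotopy category of kernels acting on $\DK^\tw(\Yy)$.

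The bimodule $B_s$ acts by $\pi_s^*\pi_{s*}$. Here $\pi_s$ is the $\PP^1\times\PP^1$-bundle that projects to the partial flag varieties of types $s$ and $\theta(s)$. Let $\Delta_x$ act by $p_!q^*$ for the correspondence $O_x\times O_{\theta(x)}$. Discarding exchanged strata, we see that $\Delta_s$ is the fiber of $B_s\to\un$. The relations in Section~\ref{sec:hecke}(2) and $\Delta_x\Delta_y\cong\Delta_{xy}$, for lengths adding, hold by base change.

The norm of $e^\lambda\in R$ acts on the stratum of $w$ by $\lambda(z)e^{\lambda+\vt_w\lambda}$, since $y_w^2=z\gamma^2$. We remove the sign by composing the norm with the automorphism of $\SBim$ induced by $e^\lambda\mapsto\lambda(z)e^\lambda$.

\subsection{Calculations in rank one}
\begin{lemma}\label{lem:LV}
Let $\alpha$ be a simple root with reflection $s$.
\begin{enumerate}
\item If $\alpha$ is a complex ascent for $w$, then $\Delta_sM_{w,\lambda}\cong M_{w^+,s\lambda}$ and $j_w^*\Delta_s\cong j_{w^+}^*$. Both isomorphisms are compatible with $s\colon S_w\to S_{w^+}$.
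\item If $\alpha$ is fixed for $w$, there is a triangle
\[M_{w^+,\lambda}\oplus M_{w^+,\lambda+\alpha}\to B_sM_{w,\lambda}\to M_{w,\lambda}^{\oplus2}.\]
\item If $\alpha$ is negated for $w$ and $\langle\lambda,\alpha^\vee\rangle$ is odd, then $B_sM_{w,\lambda}=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The fiber of the correspondence over a point of $O_w$ is an affine plane in $O_{w^+}$. Each point of $O_{w^+}$ corresponds to exactly one point of $O_w$. The stabilizers are identified by $\dot s$. Now use base change and identity (2) of Section~\ref{sec:strata}.

In the other two cases, let $L$ be the Levi subgroup with root $\alpha$ and put $\tL=\langle L,y_w\rangle$. We compute on a fiber $\PP^1\times\PP^1$ of $\pi_s$, with its action of $\tL$. Unipotent radicals can be ignored by homotopy invariance. The root $\alpha$ is fixed on the diagonal and negated on its complement.

(2) Here $\langle\lambda,\alpha^\vee\rangle=0$, so the Brauer class of $\lambda$ extends to $\tL$. By the projection formula we may assume $\lambda=0$. The pushforward from the diagonal is the motive of the $\tL$-variety $\PP^1$. It equals $\un\oplus\Ll$ for a Brauer twist $\Ll$. The group $\tT_w$ has a fixed point on this line, so $\Ll$ is trivial on $\tT_w$. As a $\tT_{w^+}$-variety the line is $\PP^1_\alpha$.

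(3) The element $m=\alpha^\vee(-1)$ is central in $\tL$. So it acts on all motives on $\pt/\tT_w$ and $\pt/\tL$, compatibly with the six functors. On $\PP^1_\lambda$, lifts of $m$ and $y_w$ anticommute. Hence $m$ twists the tautological bundle by $\epsilon^2$ and acts on $\Ll_\lambda$ by $\epsilon^2=-1$. It then acts by $-1$ on the pushforward $\mathcal F$ of $\Ll_\lambda$ to $\pt/\tL$.

Now restrict $\mathcal F$ to $\tT_{sw}$, in which the whole torus $\alpha^\vee(\Gm)$ is central. The action of this torus is a family of automorphisms of the restriction, parametrized by $\Gm$. Any two points of $\Gm$ induce the same morphism $\un\to\un\oplus\un[1]$ to its reduced $K$-motive, because $\Hom(\un,\un[1])=0$. So $m$ acts as the identity, and the restriction vanishes. Restriction from $\tL$ to $\tT_{sw}$ is conservative, since it is pullback along a $\PP^1$-bundle followed by an affine bundle.
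\end{proof}

\subsection{Cuspidal objects}
For $I$ admissible, put $E_I=M_{w_I,\lambda_I}$, with $\lambda_I$ as in Lemma~\ref{lem:class}. Let $\Mm_I$ be the subcategory generated by the $AE_I$, where $A$ is a Bott--Samelson bimodule.

\begin{lemma}\label{lem:clean}
The category $\DK^\tw(\Yy)_\lc$ is stable under all $B_s$ and is generated by the $\Mm_I$. For $C$ in this category,
\[\Hom^*(C,E_I)=\Hom^*(j_{w_I}^*C,\Ll_{\lambda_I}).\]
\end{lemma}
\begin{proof}
Suppose that $\alpha$ is negated for $w$ and $\langle\lambda,\alpha^\vee\rangle$ is even. Then $\lambda$ has the class of $\lambda_0$ or $\lambda_0+\alpha$ for some $\lambda_0\in X^{-\vt_{sw}}$. So Lemma~\ref{lem:LV} shows the following. If $s$ is a complex descent or an even negated root for $M_{w,\lambda}$, then this object lies in the subcategory generated by $M$ and $B_sM$, for a generator $M$ on a smaller stratum. Together with $B_s^2\cong B_s^{\oplus2}$ and Lemma~\ref{lem:LV}, this gives stability. By Lemma~\ref{lem:class}, the generators without such a descent are the $E_I$. Generation follows by induction on $\ell(w)$.

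It suffices to prove the formula for $C=M_{w,\lambda}$. It is clear unless $O_w$ lies in the boundary of $O_{w_I}$, that is, $w\in W_I\setminus\{w_I\}$. For such $w$ we show that $\Hom^*(M_{w,\lambda},E_I)=0$, by descending induction on $\ell(w)$.

Choose an ascent $s\in I$. As $B_s$ is self-adjoint and kills $E_I$, we have $\Hom^*(B_sM_{w,\lambda},E_I)=0$. The object $B_sM_{w,\lambda}$ is an extension of one or two copies of $M_{w,\lambda}$ and of objects $M_{w^+,\lambda'}$. The latter have no morphisms to $E_I$. This holds by induction if $w^+\ne w_I$. If $w^+=w_I$, it holds by \eqref{eq:homL}, because then $\lambda'$ is even on the coroot of $s$.
\end{proof}

\begin{lemma}\label{lem:H2}
Let $I$ and $I'$ be admissible and let $x$ be minimal in $W_IxW_{I'}$. Then $\Hom^*(\Delta_xE_{I'},E_I)=0$ unless $I=I'$ and $x\in N$. Moreover, (H2) holds for $E_I$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:clean} we have to compute $j_{w_I}^*\Delta_xE_{I'}$. It is a pushforward from the variety $Z_x$ of quadruples with
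\[(\bb_1,\bb_2)\in O_{w_I},\quad(\bb_1',\bb_2')\in O_{w_{I'}},\quad(\bb_1,\bb_1')\in O_x,\quad(\bb_2,\bb_2')\in O_{\theta(x)}.\]
Suppose that $Z_x$ is not empty. Let $\pp\supset\bb_1,\bb_2$ and $\pp'\supset\bb'_1,\bb'_2$ be the parabolic subgroups of types $I$ and $I'$. Both $x$ and $\theta(x)$ give their relative position, so $x=\theta(x)$. By minimality of $x$, both $\bb_1$ and $\bb_2$ lie in the projection of $\pp'$ to $\pp$, which has type $I\cap xI'$. They are opposite in the Levi quotient of $\pp$, so $I\subset xI'$. By symmetry $I=xI'$. Section~\ref{sec:satake} now gives $I=I'$ and $x\in N$.

For $x\in N$, the quadruple is determined by $\bb_1$, $\bb_2$ and $\pp'$. So $Z_x$ is an affine space bundle over $O_{w_I}$. The pushforward is $\Ll_{x\lambda_I}$, which is $\Ll_{\lambda_I}$ by uniqueness in Lemma~\ref{lem:class}. Hence $\tau_x$ is an isomorphism on $O_{w_I}$. If lengths add, the intermediate pair of a point of $Z_{xx'}$ lies in $O_{w_I}$. It suffices to check this at the base point, because $Z_{xx'}$ is a single orbit. So $\tau_x\tau_{x'}$ is an isomorphism on $O_{w_I}$ as well.
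\end{proof}

\subsection{Verification of the axioms}
\begin{proposition}\label{prop:K}
We have $\DK^\tw(\Yy)_\lc=\bigoplus_I\Mm_I$. The norm extends to an action of $\Hh$, and $\Mm_I$ is a non-split real Hecke module of type $I$, with $E=E_I$.
\end{proposition}
\begin{proof}
\emph{Formality.} The induction in Lemma~\ref{lem:basis}(1) applies to the functors of Section~\ref{sec:norm}. It shows that $AE_{I'}$ is an iterated extension of objects $\Delta_xE_{I'}$ with $x\in W^{I'}$. By Lemma~\ref{lem:H2} and the argument in Lemma~\ref{lem:basis}(2), the group $\Hom^*(AE_{I'},E_I)$ vanishes for $I\ne I'$. It lies in degree zero for $I=I'$.

Since each $B_s$ is self-adjoint, the $\Mm_I$ are orthogonal and $\Mm_I\simeq\Ch^b(\mathcal P_I)$. Here $\mathcal P_I$ is the ordinary additive category generated by the $AE_I$. The norm is an action of $\SBim$ on $\mathcal P_I$, so it extends to an action of $\Hh$ on $\Mm_I$. Exact functors on $\Ch^b(\mathcal P_I)$ and their transformations are determined by their restriction to $\mathcal P_I$. So $B_s$ and $\Delta_x$ still act by the geometric functors.

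\emph{(H1)--(H3).} The first two axioms follow from \eqref{eq:homL}, Lemma~\ref{lem:LV}(3) and Lemma~\ref{lem:H2}. Let $u$ be a sequence of complex reflections from $w_I$ to $w\in\mathcal C$. The class $\lambda=u\lambda_I$ depends only on $w$, because $N$ fixes $\lambda_I$. Put $E_w=M_{w,\lambda}$ and $F_w=\operatorname{RHom}(\Ll_\lambda,j_w^*-)$. Then (H3) follows from Lemma~\ref{lem:LV}(1) and Lemma~\ref{lem:clean}.

\emph{(H4).} The restriction of $\Delta_sE_w$ to $O_w$ is computed on an affine line, namely the diagonal of $\PP^1\times\PP^1$ minus a point. So it is $\Ll_\lambda$, transported by $\dot s$. This defines $\psi$, and identity (3) of Section~\ref{sec:strata} gives its semilinearity.

The fiber $\mathcal T$ of $\psi$ is the extension by zero of the restriction of $B_sE_w$ to $O_{w^+}$. As $B_sE_w$ is a pullback along $\pi_s$, the projection formula gives
\[F_w(\Delta_s\mathcal T)=F_w(B_sE_w)\otimes M_c(\A^2\setminus\A^1).\]
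Here $M_c$ is the compactly supported motive and $\A^1\subset\A^2$ is the diagonal. The second factor is the fiber of the Euler class of the normal line. The element $y_w$ acts by $-1$ on the root space and exchanges the two coordinates, so it acts trivially on the normal line. Thus the Euler class is $1-e^{\pm\alpha}$. The first factor is an extension of $F_wE_w$ and $F_w\Delta_sE_w$. The ideal $(1-e^\alpha)$ is stable under the automorphism in (H4), so (H4) follows.

\emph{Non-splitness.} Fix a generator $n$ and take $u$, $w$, $J$ from Lemma~\ref{lem:frame}. We identify $S$ with $S_w$ by $u$. Let $\pi_J$ be the projection to the partial flag varieties of types $J$ and $\theta(J)$. The functor $B_J=\pi_J^*\pi_{J*}$ is the norm of a summand of a Bott--Samelson bimodule. By (H3), there is $C\in\Hh_{I_n}$ with $h(C)\cong\Hom^*(F_wB_JE_w,S)$ as bimodules.

The class $\lambda$ of $E_w$ has a representative orthogonal to the coroots of $J$. This is automatic if $|J|=1$. If $|J|=2$, subtract a multiple of $(1-\vt_w)\varpi$ for a fundamental weight $\varpi$ of $J$. So the Brauer class extends to the Levi subgroup of $J$. The stratum $O_w$ is a bundle over its image under $\pi_J$, and the fiber is the flag variety $\Bb_J$ of this Levi subgroup. Therefore
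\[h(C)\cong K_0^{\tT_w}(\Bb_J)^\tw,\]
where $S$ acts on one side by scalars and on the other by homogeneous line bundles.

Only the smallest and the largest Bruhat cell of $\Bb_J$ are stable under $y_w$. So this module has a basis consisting of $1$ and the class $\delta$ of the base point. The elements of type $1$ are the multiples of $\delta$. Restriction to the base point sends $1$ to $1$ and $\delta$ to the Euler class $\chi$ of the tangent space. So the component of type $1$ of the element $1$ is $\delta/\chi$.

As in Step 1 of the proof of Theorem~\ref{thm:rigid}, it follows that $\chi$ divides $t_n$. Up to a unit, $\chi$ is a product of binomials $1\pm e^{\beta}$, where $\beta$ runs through the sums over the $\vt_w$-orbits of positive roots of $J$. These sums are multiples of $a_n$ of the same sign, and they add up to $2\rho_J$. By Lemma~\ref{lem:frame} we have $\langle2\rho_J,a_n^\vee\rangle=\pm2$, so $2\rho_J=\pm a_n$. Hence $\chi$ and $t_n$ are Laurent polynomials in one variable of the same width, and their extreme coefficients are units. So they differ by a unit. Thus $\delta/\chi$ has a pole at every prime factor of $t_n$.
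\end{proof}

\section{The global Soergel conjecture}\label{sec:main}
We now combine the previous sections.

\begin{theorem}\label{thm:main}
Let $G$ be simply connected and semisimple with a pinned involution $\theta$, and let $\Lambda=\Z[\frac12,i]$. There is an equivalence of $\Hh$-modules
\[\bigoplus_{I\ \mathrm{admissible}}\Dmon(\hU\bs\hG/\hG_I,\Lambda)\simeq\DK^\tw(\Yy)_\lc.\]
It sends the free local system on the closed orbit of $\hG_I$ to the cuspidal $K$-motive $E_I$.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:K}, the right-hand side is the direct sum of non-split real Hecke modules $\Mm_I$. By Proposition~\ref{prop:mon}, the summand for $I$ on the left is a real Hecke module of the same type. Now apply Theorem~\ref{thm:rigid}.
\end{proof}

For the quasi-split form we have $I=\emptyset$, and $E_\emptyset$ is the constant motive on the diagonal. Choose a reduced word $(s_1,\dots,s_k)$ for each $x\in W$. Let $X_x$ be the smooth projective variety of galleries of type
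\[(s_1,\dots,s_k,\theta(s_k),\dots,\theta(s_1))\]
in $\Bb$. The element $\gamma$ acts on it by reversing a gallery and applying $\theta$. Let $\mu\colon\bigsqcup_xX_x\to\Bb\times\Bb$ record the two ends, and let $Z$ be the fiber product of $\mu$ with itself.

\begin{corollary}\label{cor:qs}
Let $\mathcal A=(G_0(Z/\LG)^\tw_{\mathrm{red}},\star)$ be the twisted reduced $G$-theory of $Z/\LG$ with the convolution product. Then there is an equivalence
\[\Dmon(\hU\bs\hG/\hG_\emptyset,\Lambda)\simeq\Dperf(\mathcal A).\]
\end{corollary}
\begin{proof}
The motive $\mu_!\un$ is the sum of the objects $B_{s_1}\cdots B_{s_k}E_\emptyset$. The bimodules of the chosen words generate $\Hh$, so $\mu_!\un$ generates $\Mm_\emptyset$. Its endomorphisms lie in degree zero by Lemma~\ref{lem:basis}, and they form the convolution algebra $\mathcal A$ by \cite{E2}. Now use Theorem~\ref{thm:main}.
\end{proof}

\end{document}
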